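\documentclass[pra,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Berezinskii-Kosterlitz-Thouless phase in a synthetic magnetic field: a proof at flux 1/2, 1/3 and 1/5}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the uniformly frustrated XY model on the square lattice, which describes a two-dimensional lattice Bose gas in a synthetic magnetic field, has a Berezinskii-Kosterlitz-Thouless phase at flux $f=1/5$, $1/3$, $1/2$, $2/3$ and $4/5$. At every sufficiently low temperature the phase correlation is the ground-state pattern, up to a uniformly small error, multiplied by a power $|x-y|^{-\eta}$. The central time-of-flight peak of an $L\times L$ sample grows as $L^{2-\eta}$, with an explicit leading amplitude. The helicity modulus is positive, and $\eta$ is given exactly by the determinant of the stiffness tensor. The proof is a renormalization group that allows coexisting vortex lattices with different stiffness tensors, as occur at $f=1/3$.
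\end{abstract}
\maketitle

\section{Introduction}

A two-dimensional system with a $U(1)$ symmetry cannot break it at positive temperature, but its correlations may decay algebraically. This is the Berezinskii-Kosterlitz-Thouless (BKT) phase \cite{BKT}. For the ferromagnetic XY model, McBryan and Spencer proved a power-law upper bound \cite{MS} and Fr\"ohlich and Spencer a power-law lower bound \cite{FS}; see also \cite{EL}. Sharp low-temperature asymptotics have recently been obtained for the XY and Villain models \cite{OAI,PW}. All of these theorems concern ferromagnetic couplings, with one ground state up to rotation.

A transverse magnetic field, as in a Josephson-junction array, leads to the uniformly frustrated XY model \cite{Villain,TJ}. Its vortex lattices at simple fluxes have long been known \cite{TJ,Halsey}, and there is extensive numerical work on the transitions at $f=1/2$ and $f=1/3$ \cite{HPV,DT}. The closest mathematical work is that of Nussinov \cite{Nussinov}, who uses reflection positivity to establish the discrete ordering of the vortices at $f=1/2$. Vortex order does not by itself give phase coherence. We know of no published proof of a power-law lower bound for this model at a non-integer flux. The field destroys both the ferromagnetic correlation inequalities and the positivity of the dual height model.

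Cold atoms give access to the BKT regime \cite{Hadzibabic} and to synthetic fields \cite{Lin}. Xu and Gu \cite{XG} proposed to detect the frustrated transition by the central peak of the time-of-flight (TOF) image. From Monte Carlo data on a $40\times40$ lattice they obtained a transition temperature $T_c(f)$ with peaks at $f=1/2$ and $f=1/3$.

Here we prove that the BKT phase exists at both of these fluxes and at $f=1/5$, and we determine the size dependence of the central peak. We expand around the ground states with labelled contours \cite{PS} and then follow the general plan of the polymer renormalization group \cite{RG}. The reference Gaussian is tuned by a fixed-point argument, as is also done in \cite{OAI}. The new ingredient is a norm in which an excitation is first integrated with fixed boundary data and then compared with a mixture of shifted Gaussians. This one norm controls spin waves, vortices, and walls between phases of different stiffness.

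\section{The model}

In the phase-only description of the lattice Bose gas \cite{XG}, the field is $\sqrt{N_0}e^{i\theta_x}$ and
\begin{equation}
H=-J\sum_{\langle x,y\rangle}\cos(\theta_x-\theta_y+A_{xy}),\qquad \mathbf A=(0,2\pi f x_1).
\label{H}
\end{equation}
We work on the torus $\Lambda$ of side $L$, measure distances in the maximum norm, and set $\beta=J/k_BT$. The central TOF peak is
\begin{equation}
G_0=N_0L^{-2}\sum_{x,y}\langle e^{i(\theta_x-\theta_y)}\rangle .
\end{equation}
Let $Z(a)$ be the partition function with $\mathbf A$ replaced by $\mathbf A+a/L$, where $a\in\mathbb R^2$. The helicity modulus is $\Upsilon_L=-k_BT\,\partial_{a_1}^2\ln Z(0)$. The map $\theta\to-\theta$ exchanges $f$ and $1-f$, so we take $f=1/p$ with $p\in\{2,3,5\}$. We assume that $p$ divides $L$.

A bond angle $\phi_{xy}=-\phi_{yx}$ is a real number congruent to $\theta_y-\theta_x-A_{xy}$ modulo $2\pi$. We write $d$ for the gradient of a site function and for the circulation of a bond function. Thus $(d\phi)_P=2\pi(\nu_P-f)$ on each plaquette $P$, with integers $\nu_P$ that sum to $fL^2$. Lattice translations and rotations are symmetries of the model in the variables $\phi$. So are reflections, when combined with $\phi\to-\phi$.

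We need a local form of the ground-state problem. Put
\[
\alpha=\tfrac{\pi}{2}(1-f),\qquad V(t)=1-\cos t,\qquad \ell(t)=V(\alpha)+(t-\alpha)\sin\alpha .
\]
On $[0,\pi]$ let $\Delta=0$ if $p=2,3$, and $\Delta=(\ell-V)_+$ if $p=5$. For $0\le t\le\pi$ define $U(t)=V(t)+\Delta(t)$ and $U(-t)=-\Delta(t)$. If $t_1,\dots,t_4\in[-\pi,\pi]$ are the counterclockwise bond angles of $P$, set
\begin{equation}
\Phi_P=\sum_iU(t_i)-4V(\alpha)\nu_P .
\end{equation}
Since $U(t)+U(-t)=V(t)$, we have $H/J=\sum_P\Phi_P+\mathrm{const}$.

\begin{lemma}
$\Phi_P\ge0$. On $\mathbb Z^2$, the configurations with $\Phi\equiv0$ have angle $\alpha$ around each vortex $(\nu=1)$ and angle $0$ on all other bonds. Their vortices form a checkerboard $(p=2)$, every third diagonal $(p=3)$, or a $\sqrt5\times\sqrt5$ lattice $(p=5)$.
\end{lemma}

\pf The function $V-\ell$ decreases to zero on $[0,\alpha]$, increases on $[\alpha,\pi-\alpha]$, and then decreases. It is positive at $\pi$ for $p=2$ and at $5\pi/6$ for $p=3$. On $[-\pi,0]$ we have $U>\ell$, because $\ell(0)<0$ and $\Delta(t)\le t\sin\alpha$. Hence $U(t)\ge\ell(t)$ unless $p=3$ and $t>5\pi/6$, and equality requires $t\ge\alpha$. By convexity on $[0,\pi/2]$, any $n$ angles with sum at least $s\ge0$ satisfy $\sum V((t_i)_+)\ge\min\{1,nV(s/n)\}$.

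For $\nu=1$ we have $\sum t_i=4\alpha$. The tangent bound gives $\Phi\ge0$, with equality only if all $t_i=\alpha$. In the exceptional case $p=3$, $t_1>5\pi/6$, the other angles sum to at least $\pi/3$, so $\sum U\ge V(5\pi/6)+3V(\pi/9)>2=4V(\alpha)$.

For $\nu=2$, the largest possible value, all $t_i\ge0$, and $V(t)\ge2-(\pi-t)$ gives $\sum U\ge8-2\pi f>8V(\alpha)$. For $\nu<0$, use $\max\Delta=\Delta(\pi)<V(\alpha)$. At $p=5$ these two numbers are $0.483\ldots$ and $0.690\ldots$.

For $\nu=0$, if no $U(t_i)$ is negative then $\Phi\ge0$, with equality only if all $t_i\le0$. A negative term requires $p=5$ and $t_i<-3\pi/5$, and then $\sum t_i=-\alpha$. If there are two such terms, the other two angles sum to more than $4\pi/5$ and contribute at least $1>2\Delta(\pi)$. If there is only one, write $t_1=-\alpha-s$ with $0<s\le3\pi/5$. The ratio
\[
\frac{\ell(\alpha+s)-V(\alpha+s)}{s^2}=\sin\alpha\,\frac{s-\sin s}{s^2}-\cos\alpha\,\frac{1-\cos s}{s^2}
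\]
increases with $s$, so $\Delta(\alpha+s)<0.14s^2$. The other three angles contribute at least $3V(s/3)>0.16s^2$. In both cases $\Phi>0$.

Now let $\Phi\equiv0$. A nonzero angle is positive for one of its two plaquettes, which must be a vortex. So vortices are not adjacent, and each empty plaquette has $2\pi f/\alpha=4/(p-1)$ vortex neighbours. This settles $p=2$. For the other cases put a vortex at $(0,0)$.

For $p=3$, a vortex at $(2,0)$ would leave $(1,1)$ empty with three empty neighbours. So each neighbour of $(0,0)$ touches exactly one vortex at $(\pm1,\pm1)$, and these vortices form one opposite pair. The vortices therefore fill whole diagonals. These cannot cross, and the neighbour count fixes their spacing at three.

For $p=5$, the vortex next to $(1,1)$ is $(2,1)$ or $(1,2)$. No two vortices share a neighbour, so the first choice forces $(1,-2)$, $(-2,-1)$ and $(-1,2)$ in turn. It then propagates to the whole lattice. The second choice is its mirror image. \eop

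Let $S$ be the set of these ground states $\phi^\chi$. It has $2$, $6$ or $10$ elements and is a single symmetry orbit. Each $\phi^\chi$ is $p$-periodic and sums to zero over $p$ consecutive bonds of a row or column. It therefore comes from a $p$-periodic spin configuration $e^{i\theta^\chi}$. It is invariant under rotation by $\pi$ about a vortex. It is also invariant under rotation by $\pi/2$ if $p=2,5$, and under both diagonal reflections if $p=3$.

For $p$-periodic bond conductances $c_e$, define the stiffness tensor $\kappa$ by
\begin{equation}
a\cdot\kappa a=p^{-2}\min_{\psi\ \rm periodic}\ \sum_{e\in\rm cell}c_e\,(a\cdot e+d\psi_e)^2 .
\label{kappa}
\end{equation}
The harmonic approximation has $c^0_e=\cos\phi^\chi_e$ and gives tensors $\kappa^\chi_0$. Their eigenvalues are listed below, together with a weight $w$ that enters the theorem.
\[
\begin{array}{c|ccc}
f&1/2&1/3&1/5\\ \hline
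\kappa_0&1/\sqrt2&\ 2/3,\ 3/5\ &(\sqrt5-1)/2\\
w&(2+\sqrt2)/8&7/27&(10+3\sqrt5)/125
\end{array}
\]
For $p=3$ the eigenvalues are the arithmetic and harmonic means of $\frac12,\frac12,1$, along and across the stripes. For $p=5$, fourfold symmetry reduces (\ref{kappa}) to $10\kappa_0=\min_{z\in\mathbb C}\big(8|z|^2\cos\alpha+4|z-\frac{1+3i}2|^2+8|z-\frac{2+i}2|^2\big)$.

\section{Results and discussions}

\begin{theorem}
Let $f=1/p$ with $p\in\{2,3,5\}$. There are $\beta_0$ and $L_0$ such that for every $\beta\ge\beta_0$ there exist symmetry-related tensors $\kappa^\chi=\kappa_0^\chi+O(\beta^{-1/2})$ with the following properties. Put
\begin{equation}
\eta=\frac1{2\pi\beta\sqrt{\det\kappa^\chi}} .
\label{eta}
\end{equation}
Uniformly in $L\ge L_0$ divisible by $p$, and in $x\ne y$,
\begin{align}
\langle e^{i(\theta_x-\theta_y)}\rangle&=|x-y|^{-\eta}\Big[\frac1{|S|}\sum_{\chi\in S}e^{i(\theta^\chi_x-\theta^\chi_y)}+O(\beta^{-1/2})\Big],\label{corr}\\
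G_0&=N_0L^{2-\eta}\big[w+O(\beta^{-1/2})\big].\label{peak}
\end{align}
As $L\to\infty$, uniformly in $a\in\mathbb R^2$,
\begin{equation}
\frac{Z(a)}{Z(0)}\to\frac{\Theta(a)}{\Theta(0)},\qquad
\Theta(a)=\sum_{\chi\in S}\sum_{m\in\mathbb Z^2}e^{-\frac\beta2(a+2\pi m)\cdot\kappa^\chi(a+2\pi m)} .
\label{twist}
\end{equation}
Moreover $\lim_L\Upsilon_L=J[\frac12{\rm tr}\,\kappa^\chi+O(e^{-\beta})]>0$.
\end{theorem}

When $x-y\in p\mathbb Z^2$, the bracket in (\ref{corr}) is $1+O(\beta^{-1/2})$. The theorem thus gives upper and lower bounds with the same exponent at fixed temperature.

The proof uses a scale ratio $b$ and a weight $\Gamma$. We choose $b$ large, then $\Gamma$, then $\beta$. Constants $C$ and $c_i$ depend only on $p$, while $C'$ may also depend on $b$ and $\Gamma$. The closed square of radius $r$ about a site $x$ is $Q_r(x)$, and $Q_r=Q_r(0)$.

\step{Reference measure.}
A configuration now consists of angles $\theta_x$ modulo $2\pi$, unrestricted real bond angles $\phi_e$, and a label $\chi_e\in S$ on each bond. The a priori measure is Lebesgue measure in $\theta$ and counting measure in the other variables. It is invariant under $(\theta,\phi)\to(\theta+\psi,\phi+d\psi)$ for real $\psi$. Put
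\[
\xi_e=\sqrt\beta\,(\phi_e-\phi_e^{\chi_e}),\qquad (v,\xi)=\sum_ec_ev_e\xi_e,\qquad |\xi|_c^2=(\xi,\xi),
\]
where $c_e=c_e^{\chi_e}$. The reference weight is $e^{-|\xi|_c^2/2}$.

The conductances depend on a small parameter $u$, to be tuned. For $p=2,5$ take $u\in\mathbb R$ and $c=(1+u)c^0$. For $p=3$ take $u\in\mathbb R^3$, with $c=c^0+u_1$ on the bonds of the ground-state vortices and $c=c^0+u_2$ on the other bonds; $u_3$ is used below. The tensors $\kappa^\chi$ of the theorem will be those of the tuned $c^\chi$.

A plaquette is a \emph{wall} if its four labels are not all equal. It is \emph{regular} if it is not a wall and $d\xi=0$ on it. Let $N_D$ be the indicator that all plaquettes of $D$ are regular.

\step{Harmonic forms.}
Here $c$ is any $p$-periodic family of conductances in $[\frac14,2]$. A form $\zeta=d\Psi$ is harmonic in a square if $c\zeta$ has no divergence at interior sites. For $a\in p\mathbb Z^2$ put $D_a\zeta=\zeta(\cdot+a)-\zeta$.

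Let $\mathcal H_1$ be the space of periodic harmonic forms on $\mathbb Z^2$. Each is determined by its mean $\bar\zeta\in\mathbb R^2$, and equals $d(\bar\zeta\cdot(x+\pi(x)))$ with a periodic corrector $\pi(x)$. Let $\mathcal H_2$ be the space of harmonic forms with all $D_a\zeta\in\mathcal H_1$. For these we extend $D_a\zeta$ linearly to $a\in\mathbb R^2$, and define a symmetric matrix $B(\zeta)$ by $\overline{D_a\zeta}=Ba$.

Flux balance in one cell gives ${\rm tr}(\kappa B)=0$. Conversely, for such $B$ the current of $\frac12x\cdot Bx+Bx\cdot\pi(x)$ has a periodic divergence of mean zero, which a periodic correction removes. Hence $\dim\mathcal H_2=4$ for every $c$. The next lemma is a lattice form of periodic elliptic regularity \cite{AL}.

\begin{lemma}
Let $\zeta$ be harmonic in $Q_R$.

(a) For $e\subset Q_{R/2}$ we have $\zeta_e=(v_e,\zeta)$, where $v_e$ is harmonic, independent of $\zeta$, and $|v_e|_c\le C/R$.

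(b) Let $r\ge10$ and $\epsilon=r/R\le1/10$. Put $[\zeta]=r\max_{Q_{2r}}|\zeta_e|$ and $|\zeta|_*^2=\sum_{Q_{R/2}}|\zeta_e|^2$. Then $[\zeta]\le C\epsilon|\zeta|_*$, and there are $\zeta_j\in\mathcal H_j$, $j=1,2$, with
\[
[\zeta-\zeta_j]\le C\epsilon^{j+1}|\zeta|_*,\qquad R|\bar\zeta_1|+R^2|B(\zeta_2)|\le C|\zeta|_* .
\]
\end{lemma}

\pf The differences $D_a\Psi$ are again harmonic. Iterating the Caccioppoli inequality gains a factor $C/R$ in $\ell^2$ for each difference by one period. The discrete Sobolev inequality on each class of bonds modulo $p\mathbb Z^2$ then gives $|\zeta_e|\le C|\zeta|_c/R$ on $Q_{R/2}$, which is (a). It also gives $|D^j\zeta|\le CR^{-1-j}|\zeta|_*$ on $Q_{R/4}$ for $j\le2$.

Replace $\zeta$ on each class of bonds by its discrete Taylor polynomial of degree $j-1$. The error in $[\,\cdot\,]$ is $O(\epsilon^{j+1}|\zeta|_*)$. The coefficients satisfy the finite linear system that defines $\mathcal H_j$, up to $O(R^{-1-j}|\zeta|_*)$. They are therefore within that distance of a solution. The constant is uniform in $c$, because the rank of the system does not depend on $c$. \eop

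We also use the standard asymptotics of effective resistances:
\begin{equation}
\mathcal R(x,\partial Q_r(x))=\frac{\ln r}{2\pi\sqrt{\det\kappa}}+O(1),\qquad
\mathcal R(x,y)=\frac{\ln|x-y|}{\pi\sqrt{\det\kappa}}+O(1).
\label{res}
\end{equation}
The second holds on the torus and in wired squares $Q_R(x)$ with $R\ge3|x-y|$. To obtain them, use the potential $g+\pi(x)\cdot\nabla g$, with $g=\ln(x\cdot\kappa^{-1}x)$, in Dirichlet's principle. Use the conjugate stream function with its periodic corrector in Thomson's principle. Each reproduces the continuum energy per cell up to a summable error $O(|x|^{-3})$, and the cutoffs at the outer scale cost $O(1)$.

\step{The cost of a wall.}
For a label field $\chi$ let $\mathcal Z(\chi)=\int e^{-|d\psi|_c^2/2}\prod d\psi_x$. On the torus $\psi$ is pinned at one site, and in a square it vanishes on the boundary. Let $n(\chi)$ be the number of walls. On the torus, symmetry shows that all constant label fields give the same value $\mathcal Z$.

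\begin{lemma}
There is $C_0$ such that $\mathcal Z(\chi)\le e^{C_0n(\chi)}\mathcal Z(\chi_0)$. On the torus $\chi_0$ is any constant label. In a square $Q_R$ we assume that $\chi$ equals the constant $\chi_0$ outside $Q_{R/2}$.
\end{lemma}

\pf Split the walls into components, counting corner contact. Take a component $\mathcal W$ of least diameter, and on the torus suppose first that this diameter is below $L/4$. The holes of $\mathcal W$ contain no other component, so each hole has a constant label. The plaquettes touching $\mathcal W$ from outside are connected through bonds \cite{Timar}, so they share one label. Give this label to $\mathcal W$ and its holes. This removes $\mathcal W$ and creates no wall.

Interpolate linearly between the old conductances $c$ and the new ones $c'$. Then
\begin{equation}
\partial_t\ln\mathcal Z=-\tfrac12\sum_e(c'_e-c_e)\mathcal R_t(e),
\label{interp}
\end{equation}
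where $\mathcal R_t(e)$ is the resistance across $e$. Let $e$ lie in a hole at distance $j$ from $\mathcal W$. Both $\mathcal R_t(e)$ and its value in the corresponding infinite periodic network lie between the wired and free values in a square of radius about $j$. These differ by $|v_e|_c^2\le Cj^{-2}$.

At most $Cj|\mathcal W|$ bonds lie within distance $j\le{\rm diam}\,\mathcal W$ of the connected set $\mathcal W$. So the errors sum to $O(|\mathcal W|)$. The periodic terms, integrated over $t$, sum to zero over a cell. This follows by applying (\ref{interp}) to two constant labels on arbitrarily large tori. Only $O(|\mathcal W|)$ incomplete cells remain. Thus $\ln\mathcal Z$ changes by $O(|\mathcal W|)$.

Repeat this procedure. If only components of diameter at least $L/4$ remain, relabel the whole torus at once. The same count then holds for all $j\le L$. \eop

\step{The norm.}
Let $D$ be a union of closed plaquettes, and let $F$ be a function of the variables in $D$. Define $I_DF$ by integrating over the sites and bonds in the interior of $D$, with the reference weight of the interior bonds. It is a function of the boundary data.

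A \emph{majorant} on $D$ is a function
\begin{equation}
M=\mathbf 1[\chi\text{ and }d\phi\text{ take prescribed values on }D]\ e^{(v,\xi)-|v|_c^2/2},
\label{maj}
\end{equation}
where $v$ is a real form on the interior bonds. Its effect is to replace $e^{-|\xi|_c^2/2}$ by $e^{-|\xi-v|_c^2/2}$. Let $n(M)$ be its number of walls. We define the seminorm
\begin{equation}
\|F\|_D=\inf\Big\{\int\mu(dM)\,e^{C_0n(M)}:\ |I_DF|\le\int\mu(dM)\,I_DM\ \text{ for all boundary data}\Big\},
\end{equation}
where $\mu$ runs over positive measures. A one-dimensional Gaussian integral shows that
\begin{equation}
e^{t(v,\xi)^2}\text{ is a mixture of the exponentials in (\ref{maj}), of mass}\le\sqrt2,\quad\text{if }0\le t|v|_c^2\le\tfrac14 .
\label{mix}
\end{equation}

\begin{lemma}
Let $F_i$ live on disjoint domains $D_i\subset D$. If $D$ is a union of $n$ squares, then
\[
\Big\|N_{D\setminus\cup D_i}\prod F_i\Big\|_D\le|S|^n\prod\|F_i\|_{D_i}.
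\]
On the torus, for any twist,
\[
\Big|\int e^{-|\xi|_c^2/2}N_{\Lambda\setminus\cup D_i}\prod F_i\Big|\le C\mathcal Z\prod\|F_i\|_{D_i},
\]
where the Jacobian from $\theta$ to $\psi$ and the volume of the global rotation are absorbed in the measure.
\end{lemma}

\pf Integrate the interior of each $D_i$ first and insert its majorants. A product of majorants times $N$ is either zero or a majorant, once the labels are fixed. The labels are already fixed, except on those components of $D$ that contain no $D_i$. Wall numbers add. This proves the first bound.

On the torus a majorant restricts $\xi$ to a family of translates of the space of gradients, indexed by windings $m\in\mathbb Z^2$. Each translate contributes at most $\mathcal Z(\chi)e^{-c_1\beta|m-m_0|^2}$, for some $m_0\in\mathbb R^2$. Sum over $m$ and use Lemma 3. \eop

From now on, a function is extended to a larger domain by multiplying it by $N$ on the added plaquettes.

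\step{Contraction.}
Let $F$ live on $Q_r$ and have charge $q\in\{0,\pm1\}$ under global rotations. Extend it to $Q_R$. Then $I_{Q_R}F$ vanishes unless the boundary has a constant label $\chi$. In that case the circulation of $\xi$ around the boundary is $2\pi\sqrt\beta\,m$ with $m\in\mathbb Z$.

If $m=0$, the boundary data are $\theta=\theta^\chi+\Psi/\sqrt\beta$ and $\xi=d\Psi$. Extend $\Psi$ harmonically, put $\zeta=d\Psi$, and define $h$ by
\begin{equation}
I_{Q_R}F=e^{iq\Psi(0)/\sqrt\beta}\,h(\zeta)\,I_{Q_R}N .
\end{equation}
There is one such function for each label.

Let $\omega$ be the harmonic part in $Q_R$ of the infinite-volume Gaussian gradient field with conductances $c^\chi$. For $q=0$ put $h^\infty(\zeta)=\mathbb E\,h(\zeta+\omega)$. By the Markov property, for $\zeta\in\mathcal H_2$ this is the limit of $h(\zeta)$ along increasing squares. It therefore does not depend on the square used. Subscripts $0,1,2$ denote the homogeneous Taylor terms at $\zeta=0$.

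\begin{lemma}
Let $\|F\|_{Q_r}\le1$, $r\ge10$, and let $\epsilon=r/R$ be sufficiently small.

(a) $h$ is entire, and $|h(\zeta)|\le e^{C[\zeta]^2}$ for complex harmonic $\zeta$.

(b) If $h(0)=0$ for every label, then $\|F\|_{Q_R}\le C(\epsilon+e^{-\sqrt\beta})$.

(c) Let $q=0$. Suppose for every label that $h^\infty_0=0$, that $|h_1^\infty(\zeta)|\le\sigma|B(\zeta)|$ on $\mathcal H_2$, and that $|h^\infty_2(\zeta)|\le\sigma|\bar\zeta|^2$ on $\mathcal H_1$. Then $\|F\|_{Q_R}\le C(\sigma R^{-2}+\epsilon^3+e^{-\sqrt\beta})$.
\end{lemma}

\pf (a) Let $\psi$ be $\Psi-\Psi(0)$ times a linear cutoff that equals $1$ on $Q_{r+1}$ and is supported inside $Q_{2r}$. Write $c\zeta=d^*\lambda$, where $\lambda$ is a plaquette function that vanishes at a central plaquette. Let $\tilde\lambda$ be $\lambda$ cut off in the same way. The form $v=c^{-1}d^*\tilde\lambda-d\psi$ vanishes on $Q_r$, and $|v|_c+|d\psi|_c\le C[\zeta]$.

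Shift the integration variables by $(\Psi-\psi)/\sqrt\beta$. On $Q_r$ this is a constant rotation, which produces the phase $e^{iq\Psi(0)/\sqrt\beta}$. The new field $\xi$ vanishes on $\partial Q_R$ and is closed outside $Q_r$. Hence $\sum_e\xi_e\,d^*(\lambda-\tilde\lambda)_e=0$, that is, $(\zeta-d\psi,\xi)=(v,\xi)$. Since also $(\zeta,d\psi)=0$,
\[
h(\zeta)=e^{-(d\psi,d\psi)/2}\ \frac{I_{Q_R}(Fe^{-(v,\xi)})}{I_{Q_R}N}\bigg|_{\Psi=0}.
\]
Both $v$ and $\psi$ are linear in $\zeta$, so this formula continues to complex $\zeta$. Integrate inside $Q_r$ and insert the majorants of $F$. The factor $|e^{-(v,\xi)}|$ adds a further real shift, at the price $e^{|{\rm Re}\,v|_c^2/2}$. A shifted Gaussian with prescribed $\chi$ and $d\phi$ integrates to at most $\mathcal Z(\chi)$. Lemma 3 now gives (a).

We next dispose of the sectors $m\ne0$. Let $\lambda$ be the cutoff itself, as a plaquette function, and let $v=c^{-1}d^*\lambda$. Then $v$ vanishes on $Q_r$, $|v|_c\le C$, and $(v,\xi)=2\pi\sqrt\beta\,m$. In the sector $m$, with $\pm$ the sign of $m$,
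\[
1=e^{-2\pi\sqrt\beta|m|+|v|_c^2/2}\ e^{\pm(v,\xi)-|v|_c^2/2}.
\]
Each majorant of $F$ belongs to one sector. Multiplying it by this identity shows that all sectors $m\neq0$ together have norm at most $Ce^{-\sqrt\beta}$.

For $m=0$ put $W(\zeta)=e^{c_2|\zeta|_*^2}$ with $c_2$ small. By Jensen's inequality, $W$ is at most the average over $e\subset Q_{R/2}$ of $e^{Cc_2R^2\zeta_e^2}$. On regular configurations $\zeta_e=(v_e,\xi)$, and ${\rm Var}\,\omega_e\le|v_e|_c^2$. Lemma 2(a) and (\ref{mix}) therefore give
\[
\|WN\|_{Q_R}\le C,\qquad\mathbb E\,W(\omega)\le C .
\]
It is thus enough to bound $|h|/W$. Apply Cauchy's estimate to $h(z\zeta)$ on the circle $|z|=c_3/\epsilon$, with $c_3$ small. For $j\le2$ this gives
\begin{equation}
|h(\zeta)-h_0-\dots-h_j(\zeta)|\le C\epsilon^{j+1}W(\zeta).
\label{taylor}
\end{equation}
The case $j=0$ proves (b).

For (c), apply the same estimate to $h(\zeta+z\omega)$ and use $\mathbb E\,\omega=0$. This gives $|h^\infty-h|\le C\epsilon^2$ on $[\zeta]\le1$, and hence $|h_j^\infty(\zeta)-h_j(\zeta)|\le C\epsilon^2[\zeta]^j$. Now replace $\zeta$ by $\zeta_2$ in $h_1^\infty$ and by $\zeta_1$ in $h^\infty_2$. Lemma 2(b) and the hypotheses give
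\[
|h_j(\zeta)|\le C(\sigma R^{-2}+\epsilon^3)|\zeta|_*^j,\qquad j=1,2 .
\]
Finally, (\ref{taylor}) gives $0=h_0^\infty=h_0+\mathbb E\,h_2(\omega)+O(\epsilon^3)$, so the same bound holds for $j=0$. \eop

\step{Polymers and their moments.}
Let $r_k=10b^k$. At scale $k$, two sites are \emph{linked} if their distance is at most $5r_k$. A polymer is a finite nonempty set $X$ of sites, called anchors, that is connected by links. Its domain is $D_k(X)=\bigcup_{x\in X}Q_{r_k}(x)$. We shall construct real functions $K_k(X)$ of $(\phi,\chi)$ on $D_k(X)$, covariant under all symmetries, such that
\begin{equation}
Z(a)=e^{\mathcal E_k}\int e^{-|\xi|_c^2/2}\sum_{\{X_i\}}N_{\Lambda\setminus\cup D_k(X_i)}\prod_iK_k(X_i).
\label{rep}
\end{equation}
The sum is over families of mutually unlinked polymers, and $\mathcal E_k$ does not depend on $a$. The construction is local, so it also defines $K_k$ on $\mathbb Z^2$. Put
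\[
\|K_k\|=r_k^2\,\sup_x\sum_{X\ni x}\Gamma^{|X|-1}\|K_k(X)\|_{D_k(X)} .
\]

Let $h^\infty(x;\zeta)$ be the function associated with $K_k(\{x\})$. With ${\rm av}$ denoting the average over $x$ in a period cell, define
\begin{equation}
E_k={\rm av}\,h_0^\infty(x),\qquad s^{(1)}_k(\zeta)={\rm av}\,h_1^\infty(x;\zeta-D_x\zeta),\qquad s_k^{(2)}(\zeta)={\rm av}\,h^\infty_2(x;\zeta).
\label{mom}
\end{equation}
Here $s^{(1)}$ is defined on $\mathcal H_2$ and $s^{(2)}$ on $\mathcal H_1$. Each averaged quantity is periodic in $x$.

By symmetry, $E_k$ is the same for all labels, and the moments for one label determine the others. Rotation by $\pi$ shows that $s^{(1)}$ vanishes on $\mathcal H_1$, so $s^{(1)}$ depends only on $B$. For $p=2,5$, rotation by $\pi/2$ sends $B$ to $-B$. Then $s^{(1)}=0$, and $s^{(2)}$ is a multiple of $|\bar\zeta|^2$. For $p=3$, the diagonal reflections leave two components of $s^{(2)}$ and force $s^{(1)}\propto B_{11}-B_{22}$. The surviving components form a vector $s_k$ of the same dimension as $u$. By Lemma 5(a),
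\begin{equation}
r_k^2|E_k|+|s_k|\le C\|K_k\|.
\label{mombound}
\end{equation}

We shall group objects into polymers by the usual tree bound. Suppose that objects $o$ have anchor sets $X_o$ and weights $a_o\ge0$, and that $\sup_xr_k^2\sum_{o:\,x\in X_o}a_oe^{|X_o|}\le\varepsilon$ is small. By induction on the depth of a spanning tree, the nonempty families connected by links to a given set $X$ have total weight at most
\begin{equation}
e^{C\varepsilon|X|}-1\le C\varepsilon e^{|X|}.
\label{tree}
\end{equation}
In particular, clusters of two or more objects through a given site weigh at most $C\varepsilon^2r_k^{-2}$. We always include the factor $(|S|\Gamma)^{|X_o|}$ in $a_o$.

\step{The initial expansion.}
Take $|\phi_e|\le\pi$ and fix $\delta=1/100$. A plaquette is \emph{good}, with label $\chi$, if $|\phi-\phi^\chi|\le\delta$ on all bonds within distance $10$ of it. Otherwise it is \emph{bad}. Adjacent good plaquettes have the same label. Give that label to their bonds, and average all other labels uniformly over $S$.

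By Lemma 1 and compactness, there are $R_0\ge30$ and $c_4>0$ such that every bad plaquette is within distance $R_0$ of a plaquette with $\Phi\ge c_4$. A \emph{contour} $\mathcal C$ is a component, counting corner contact, of the $R_0$-neighbourhood of the bad set. It satisfies $\sum_{P\in\mathcal C}\Phi_P\ge c_5|\mathcal C|$.

For a given bad set, we impose the status and the labelling rule explicitly within distance $15$ of that set. These conditions involve only bonds of the contours. On all other plaquettes they are then equivalent to regularity together with $|\xi_e|\le\delta\sqrt\beta$.

On a good plaquette, $U'$ has the same value $\nu_P\sin\alpha$ at all four ground-state angles, and $d\xi=0$. Hence $\Phi_P=\sum_eU_{e,P}$, where $U_{e,P}\ge0$ is the remainder of the first-order Taylor expansion of $U$. The two remainders of a bond add up to the corresponding remainder $V_e$ of $V$. A bond outside the contours therefore carries its reference weight times
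\[
1+F_e=\mathbf 1[|\xi_e|\le\delta\sqrt\beta]\ e^{c_e\xi_e^2/2-\beta V_e}.
\]
Since $|\beta V_e-\frac12c^0_e\xi_e^2|\le|\xi_e|^3/(6\sqrt\beta)$,
\begin{equation}
\big|F_e-\tfrac12(c_e-c_e^0)\xi_e^2\big|\le C(|u|^2+\beta^{-1/2})\,e^{c_e\xi_e^2/4}.
\label{Fe}
\end{equation}

Split $F_e=F_{e,x}+F_{e,x'}$ between the ends of $e$, with
\[
F_{e,x}=\tfrac12F_e+u_3\,j_e\,\xi_{xx'} .
\]
The last term is present only for $p=3$. There $j_e=+1$ on horizontal and $-1$ on vertical bonds for one stripe direction, with opposite signs for the other direction. This rule respects all symmetries.

Expand the product over bonds. The objects are the factors $F_{e,x}$, anchored at $x$, and the contours, anchored at all their sites. Each bond occurs in at most one object. Group the objects into polymers at scale $0$. This gives (\ref{rep}) for $k=0$.

Pointwise majorants on distinct bonds multiply. By (\ref{mix}) and (\ref{Fe}), $F_{e,x}$ has a majorant mixture of mass $C(|u|+\beta^{-1/2})$. A contour has weight at most $e^{-c_5\beta|\mathcal C|}$, since the terms $U_{e,P}$ left on its boundary bonds are nonnegative. It has at most $C^{|\mathcal C|}$ patterns of status, labels and vorticities. On each of its bonds $|\xi_e|\le2\pi\sqrt\beta$, and on this interval the inverse reference weight is bounded by $C\int_{|v|\le7\sqrt\beta}e^{c_e(v\xi_e-v^2/2)}dv$. The mass of a contour, including the wall cost, is therefore at most $(C\beta^2e^{-c_5\beta})^{|\mathcal C|}$. By (\ref{tree}),
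\[
\|K_0\|\le C(|u|+\beta^{-1/2})+C'(|u|^2+\beta^{-1}).
\]

To first order in $u$, the moments (\ref{mom}) are
\[
s_0^{(2)}(\zeta)=\frac1{2p^2}\sum_{e\in\rm cell}(c_e-c^0_e)\zeta_e^2,\qquad s_0^{(1)}(\zeta)=\pm u_3(B_{11}-B_{22}).
\]
For $p=2,5$ the first is $\frac12u\kappa_0|\bar\zeta|^2$. For $p=3$, $|\zeta_e|$ is constant when $\bar\zeta$ points along the stripes, and proportional to $1/c_e^0$ when it points across them. The two components are then nonzero multiples of $2u_1+u_2$ and $8u_1+u_2$. In every case the linear map $u\mapsto s_0$ is invertible, and we change coordinates so that it is the identity.

Let $\tau=C_*\beta^{-1/2}$ with $C_*$ a large constant. For $|u|\le\tau$ and large $\beta$ we obtain
\begin{equation}
\|K_0\|\le C_1\tau,\qquad|s_0-u|\le\tau/2,
\label{init}
\end{equation}
with $C_1$ independent of $b$ and $\Gamma$.

\step{The renormalization step.}
The step rearranges (\ref{rep}) without integrating anything. It has four parts.

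(i) Move the anchor of each polymer $\{x'\}$ to $x$ with probability $\rho(x-x')$, where $\rho(x)=p^{-4}(p-|x_1|)_+(p-|x_2|)_+$. On every class modulo $p\mathbb Z^2$, the kernel $\rho$ has mass $p^{-2}$ and zero first moment.

(ii) For $|X|\ge2$, replace the anchor set by a smallest $X'\subset X$ such that every site of $X$ is in $X'$ or is linked to it. Choose uniformly among such sets. Each colour class of a spanning tree has the required property, so $|X'|\le|X|/2$.

(iii) Insert $1=(1-E_k)^{-L^2}\prod_x(1-E_k)$. Absorb the first factor in $e^{\mathcal E_{k+1}}$, and expand the product into scalar objects $-E_k$ anchored at sites.

(iv) Group all objects by links at scale $k+1$. Define $K_{k+1}(X)$ as the sum over clusters whose anchor sets have union $X$, each extended to $D_{k+1}(X)$. The old polymers in a cluster are still required to be mutually unlinked at scale $k$.

Anchors move by at most $5r_k$. So old domains lie inside new ones, and the old constraints act only within a cluster. Thus (\ref{rep}) holds at scale $k+1$, with all symmetries preserved.

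Consider first the clusters with one object of type (i) or (iii). At the site $x$ they sum to
\[
F=\sum_{x'}\rho(x-x')K_k(\{x'\})-E_kN .
\]
This lives on $Q_{2r_k}(x)$ and has norm at most $Cr_k^{-2}\|K_k\|$. By the two properties of $\rho$, it has $h_0^\infty=0$, $h_1^\infty=s_k^{(1)}$ on $\mathcal H_2$, and $h_2^\infty=s_k^{(2)}$ on $\mathcal H_1$. It therefore contributes exactly $s_k$ to $s_{k+1}$. By Lemma 5(c), it contributes to $\|K_{k+1}\|$ at most
\[
C_2|s_k|+C(b^{-1}+b^2e^{-\sqrt\beta})\|K_k\|,
\]
with $C_2$ independent of $b$ and $\Gamma$.

Clusters with one object of type (ii) contribute at most $b^2|S|\Gamma^{-1}\|K_k\|$, by Lemma 4 and $|X'|\le|X|/2$. Larger clusters contribute at most $C'\|K_k\|^2$, by Lemma 4 and (\ref{tree}). The moments of these two parts are bounded as in (\ref{mombound}).

Put $C_3=\max(1,C_1,4C_2)$. Choosing $b$, then $\Gamma$, then $\beta$ large, we conclude that $\|K_k\|\le C_3\tau$ implies
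\begin{equation}
\|K_{k+1}\|\le C_2|s_k|+\tfrac14\|K_k\|,\qquad|s_{k+1}-s_k|\le\frac{\|K_k\|}{8C_3}.
\label{flow}
\end{equation}

\step{Tuning.}
We work on $\mathbb Z^2$. Each $s_k$ is a finite combination of Gaussian integrals, and is continuous in $u$ by dominated convergence. If $|s_j|\le\tau2^{-j}$ for all $j\le k$, then (\ref{init}) and (\ref{flow}) give
\begin{equation}
\|K_j\|\le C_3\tau2^{-j}
\label{decay}
\end{equation}
for all $j\le k+1$.

Choose a continuous $\varphi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Put
\[
\Xi_k(u)=(s_{k+1}-s_k)\prod_{j\le k}\varphi(2^j|s_j|/\tau).
\]
Then $|\Xi_k|\le\tau2^{-k}/8$. The continuous map $u\mapsto u-s_0-\sum_k\Xi_k$ sends the ball $|u|\le\tau$ into itself. By Brouwer's theorem there is a $u$ with $s_0+\sum_k\Xi_k=0$.

For this $u$, suppose that the cutoffs with $j<k$ equal $1$. Then $s_k=-\sum_{j\ge k}\Xi_j$, so $|s_k|\le\tau2^{-k}/4$ and the next cutoff also equals $1$. Hence (\ref{decay}) holds for all $j$. We fix this $u=O(\beta^{-1/2})$, which defines $\kappa^\chi$ and $\eta$.

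On the torus, let $k_L$ be the last scale with $100r_k\le L$. Up to this scale the single-anchor activities are those of $\mathbb Z^2$, as functions of $(\phi,\chi)$ and for every twist. So $E_k$ and $s_k$ are unchanged. The proof of (\ref{flow}) applies to all polymers on the torus, and (\ref{decay}) holds there for $j\le k_L$.

\step{The stiffness.}
At scale $k_L$ the empty family in (\ref{rep}) has a constant label and a closed form $\xi$ with periods $\sqrt\beta(2\pi m-a)$. Its integral is $\mathcal Z\Theta(a)$. By Lemma 4, all other families contribute at most $C\mathcal Z(e^{C'\|K_{k_L}\|}-1)$. Therefore
\begin{equation}
Z(a)=e^{\mathcal E_{k_L}}\mathcal Z\,\big[\Theta(a)+O(\tau2^{-k_L})\big],
\label{Zfinal}
\end{equation}
which proves (\ref{twist}).

From (\ref{H}) we have $|Z(a+ia')|\le e^{C\beta|a'|^2}Z(a)$ for $|a'|\le1$. By Vitali's theorem the derivatives of $Z(a)/Z(0)$ converge too. The terms with $m\ne0$ contribute $O(e^{-\beta})$. The average of $\kappa^\chi_{11}$ over $S$ is $\frac12{\rm tr}\,\kappa^\chi$, because $S$ is invariant under rotation by $\pi/2$. This gives the limit of $\Upsilon_L$.

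\step{The correlation function.}
Insert $e^{i\theta_x}$ and $e^{-i\theta_y}$ as two further objects, whose anchors $x$ and $y$ we call marks. The unmarked activities and $\mathcal E_k$ do not change. A polymer carrying the nonempty set of marks $Y\subset\{x,y\}$ has an activity $K^Y_k(X)$, and we set
\[
\|K^Y_k\|=\sum_X\Gamma^{|X\setminus Y|}\|K_k^Y(X)\|_{D_k(X)} .
\]
For marked polymers we use rule (ii) only, with the requirement $Y\subset X'$. A spanning forest rooted at $Y$ shows that $|X'\setminus Y|\le|X\setminus Y|/2$.

Let $k_*$ be the first scale at which $x$ and $y$ are linked. Polymers with one mark occur only for $k<k_*$. Let $O_k^Y$ be the activity on $X=Y$ given by the bare insertions times $N$, with the convention $O_k^{\{x,y\}}=0$ for $k<k_*$. Put $\gamma_k=\min(r_k,|x-y|)^{-\eta/2}$, and take $\beta$ so large that $(100b)^\eta\le2$. Gaussian integration and (\ref{res}) give
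\begin{equation}
\|O_k^Y\|\le C\gamma_k^{|Y|},\qquad|h_O(0)|\ge\gamma_k^{|Y|}/C .
\label{O}
\end{equation}
Here $h_O$ belongs to a nonzero $O^Y_k$ in the square of radius $r_{k+1}$ about a mark. For two marks, the upper bound follows from Lemma 4 applied to disjoint squares of radius about $|x-y|/10$.

We write $K_k^Y=z_k^YO_k^Y+\tilde K_k^Y$, where the number $z_k^Y$ may depend on the labels at the marks. Put $\delta_k^Y=\gamma_k^{-|Y|}\|\tilde K_k^Y\|$. Initially $z_0^Y=1$ and $\delta_0^Y\le C'\tau$. As long as $|z|\le2$ and $\delta^Y_k\le1$, the step produces the following terms.

(1) The bare term $z_k^YO_k^Y$ becomes $z_k^YO_{k+1}^Y$.

(2) The term $\tilde K_k^Y(Y)$ lives in the square of radius $6r_k$ about a mark. For each label, subtract the multiple $h(0)/h_O(0)$ of $O_k^Y$ and add this coefficient to $z_k^Y$. By Lemma 5(a) and (\ref{O}), the coefficient is at most $C\delta_k^Y$. By Lemma 5(b), the rest has new norm at most $C(b^{-1}+e^{-\sqrt\beta})\|\tilde K_k^Y\|$.

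(3) A lone polymer with $X\ne Y$ gains a factor $C\Gamma^{-1/2}$ from the removal of anchors.

(4) Clusters that contain an unmarked object have norm at most $C'\|K_k\|\gamma_k^{|Y|}$, by (\ref{tree}).

(5) Two singly marked polymers may merge. Their bare terms do so only at scale $k_*$, where they define $z^{\{x,y\}}=z^xz^y$. The other products have norm at most $C'(\delta_k^x+\delta_k^y)\gamma_k^2$.

We require $b$ and $\Gamma$ to be large enough for (2) and (3) as well. Then
\[
\delta^x_{k+1}\le\tfrac14\delta_k^x+C'\tau2^{-k},\qquad
\delta^{\{x,y\}}_{k+1}\le\tfrac14\delta_k^{\{x,y\}}+C'(\tau2^{-k}+\delta_k^x+\delta^y_k),
\]
and likewise for $y$, with the single-mark terms absent for $k\ge k_*$. By induction $\delta_k^Y\le C'\tau2^{-k}$ and $z_k^Y=1+O(\tau)$, uniformly in $x$, $y$ and $L$.

At scale $k_L$, the term that contains only the bare insertions is Gaussian. By (\ref{res}), for the label $\chi$ it equals
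\[
\mathcal Z\,e^{i(\theta_x^\chi-\theta_y^\chi)}e^{-\mathcal R(x,y)/2\beta}\,[1+O(\tau)]
=\mathcal Z\,e^{i(\theta_x^\chi-\theta_y^\chi)}|x-y|^{-\eta}\,[1+O(\tau)],
\]
with the nonzero windings included in the error. By Lemma 4, all other terms sum to at most $C'\tau\gamma_{k_L}^2\mathcal Z\le2C'\tau|x-y|^{-\eta}\mathcal Z$. Dividing by (\ref{Zfinal}) proves (\ref{corr}).

\step{The central peak.}
The average of $|(L/\max(1,|x-y|))^\eta-1|$ over $x$ and $y$ is $O(\eta)$. Summing (\ref{corr}) therefore gives (\ref{peak}), where $w$ is the average over $\chi$ of $|{\rm av}\,e^{i\theta^\chi}|^2$.

The magnetic translation $\theta(x_1,x_2)\to\theta(x_1+1,x_2)-2\pi fx_2$ permutes the ground states. So the averaged Fourier weight is the same at the $p$ momenta $(0,2\pi n/p)$. By Parseval's identity, $pw$ is the mean squared modulus of the row average of $e^{i\theta^\chi}$. In each period of a row, $\theta^\chi$ takes two values that differ by $\alpha$, on $j$ and $p-j$ sites, with $j=1,1,2$ for $p=2,3,5$. Hence
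\[
w=p^{-3}\,|j+(p-j)e^{i\alpha}|^2 ,
\]
as tabulated. This completes the proof of the theorem. \eop

\step{Discussion.}
At high temperature the standard expansion gives exponential decay, and $G_0/N_0$ stays bounded. If $T_c(f)$ is defined as the supremum of the temperatures at which $G_0$ is unbounded in $L$, the theorem therefore gives $0<T_c(f)<\infty$ at all five fluxes.

At low temperature the normalized peak $G_0/(N_0L^2)$ tends to zero as $L^{-\eta}$, with
\[
\eta=\frac{k_BT}{2\pi J}\,\big[1+O(\beta^{-1/2})\big]\times
\begin{cases}\sqrt2,&f=1/2,\\ \sqrt{5/2},&f=1/3,\ 2/3,\\ (1+\sqrt5)/2,&f=1/5,\ 4/5.\end{cases}
\]
This slow decay is consistent with the peak behaving like a magnetization on a lattice of fixed size, as in \cite{XG}.

Equation (\ref{twist}) has the winding-sum form familiar from unfrustrated superfluids \cite{PSv}. At $f=1/2$ and $1/5$ it gives the usual relation $\eta=k_BT/(2\pi\Upsilon)$, up to exponentially small terms. At $f=1/3$ this relation fails slightly. The two stripe directions have different tensors, so $\Upsilon/J$ measures the arithmetic mean of the principal stiffnesses, while $\eta$ measures their geometric mean. As $T\to0$ these tend to $19/30$ and $\sqrt{2/5}$.

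\section{Conclusions}

We have proved that the uniformly frustrated XY model has algebraic phase order and a positive helicity modulus at low temperature for $f=1/5$, $1/3$, $1/2$, $2/3$ and $4/5$. These include the two principal peaks of the numerical phase diagram of \cite{XG}. The central TOF peak scales as $L^{2-\eta}$, and (\ref{eta}) relates its exponent exactly to the response to a twist.

The result concerns the classical phase model (\ref{H}), and the threshold $\beta_0$ is not explicit. We do not determine the value of $T_c(f)$ or the nature of the transition. To treat another rational flux in the same way, one needs an analogue of Lemma 1, together with the symmetry and invertibility checks made above for the moments.

\end{document}
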